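\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mb}{\overline{M}}
\newcommand{\sHom}{{\mathcal H}\!\mathit{om}}
\newcommand{\sEnd}{{\mathcal E}\!\mathit{nd}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Horn inequalities for big quantum cohomology]
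{Horn inequalities for the big quantum cohomology of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines which genus zero Gromov-Witten invariants of a
complex Grassmannian are non-zero.  More generally, given a degree $d$
and Schubert varieties in general position, we decide whether some
rational curve of degree $d$ meets all of them.  There is no
restriction on the Grassmannian, the degree, or the number and shape
of the Schubert varieties.  The answer (Theorem~\ref{thm:main}) is a
finite list of inequalities, indexed by the small quantum Schubert
calculus of smaller Grassmannians.  We also determine which
Gromov-Witten classes in $H^*(\Mb_{0,m})$ are non-zero.

In degree zero this is Horn's problem, solved by Klyachko \cite{Kl}
and Knutson and Tao \cite{KT}.  Belkale \cite{Be} solved the problem
for the small quantum ring, where the marked points are held fixed on
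$\P^1$.  The invariants of the big quantum ring count curves whose
marked points move.  Their non-vanishing is an interpolation problem,
governed by the normal bundle of the curve.  It is understood for
projective spaces (see \cite{Ra}), and Landesman \cite{La} treated
smooth scrolls of minimal degree through general points.  For other
Grassmannians even point conditions show unexpected behavior.  This
was discovered by Coskun, Larson, and Vogt \cite{CLV}; see also Cao
\cite{Ca}.

Our starting point is Buch's observation \cite{Bu} that the span and
the kernel of a curve satisfy Schubert conditions of their own, so
that a parameter count on another Grassmannian can show that the curve
does not exist.  (It later led to the theorem of \cite{BKT} that
three-point invariants are classical.)  We prove a converse.  The
Schubert conditions force the tautological bundles on the curve to
have certain subbundles.  Whenever no curve exists, either one of
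these subbundles or its span fails a parameter count.

To prove this we study a minimal problem without solutions.  The flags
for which it can be solved form a hypersurface, and a conormal vector
to this hypersurface is a tuple of nilpotent matrices $A_i$.  If the
flags determine the moduli of the marked points up to finitely many
choices, then a subbundle fails its parameter count.  Otherwise the
curve can be broken in two.  We then use that a conormal variety is
Lagrangian to show that all products $A_iA_j$ vanish
(Theorem~\ref{thm:products}), and this leads to a span.

The tangent space method is that of Belkale \cite{Be}, and we use
Crawley-Boevey's parabolic version \cite{CB} of a theorem of Schofield
\cite{Sc}.  The link between nilpotent Higgs fields and Lagrangian
subvarieties goes back to Laumon \cite{Lau}.  Our first family of
inequalities resembles Laman's count in rigidity theory, whose
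relation to $\Mb_{0,m}$ is explained in \cite{BELL}, and a motion is
followed to the boundary of $\Mb_{0,m}$ in \cite{GGLS}.

\section{Preliminaries}

Let $X=\Gr(l,E)$ where $E=\C^n$ and $n=l+k$.  A complete flag
$F\in\Fl=\Fl(E)$ and a partition $\lambda$ in the $l\times k$
rectangle give the Schubert variety
\[
 \Omega_\lambda(F)=\{x\in X \mid \dim(x\cap F_{k+j-\lambda_j})\geq j
 \text{ for } 1\leq j\leq l\}
\]
of codimension $|\lambda|$ and class $\sigma_\lambda$.  We call the
problem $(d;\lambda^1,\dots,\lambda^m)$ {\em solvable\/} if, for
general flags $F^1,\dots,F^m$, there are a morphism $f:\P^1\to X$ of
degree $d$ and distinct points $p_i\in\P^1$ such that
$f(p_i)\in\Omega_{\lambda^i}(F^i)$ for all $i$.  When
$\sum|\lambda^i|=lk+dn+m-3$, and $d>0$ or $m\geq3$, the Gromov-Witten
invariant $\langle\sigma_{\lambda^1},\dots,\sigma_{\lambda^m}\rangle_d$
counts these pointed maps up to isomorphism \cite{FP}.  It is
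therefore non-zero exactly when the problem is solvable.  The {\em
dual problem\/} is the same problem viewed on $\Gr(k,E^\vee)$; one
exchanges $l$ with $k$ and conjugates the partitions.

A map $f$ of degree $d$ corresponds to an exact sequence $0\to S\to
E\otimes\O\to Q\to0$ on $\P^1$ with $\deg Q=d$.  Following \cite{Bu},
the {\em span\/} of $f$, or of $S$, is the sum of the spaces $f(t)$,
and the {\em kernel\/} is their intersection.  By
\cite[Lemma~1]{Bu} they have dimensions at most $l+d$ and at least
$l-d$.  A bundle $V$ on $\P^1$ is {\em balanced\/} if $H^1(\sEnd
V)=0$, and {\em negative\/} if all its summands have negative degree.
The subbundles of given rank and degree in a balanced bundle form a
smooth irreducible variety, and a general one is balanced with
balanced quotient \cite[\S2]{Be}.  In particular, the span of a
general map has dimension $\min(n,l+d)$.

Fix distinct points $p_1,\dots,p_m$, set $P=\sum p_i$, and let
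$\omega$ be the canonical bundle of $\P^1$.  A {\em parabolic
bundle\/} is a vector bundle with an increasing filtration, indexed by
$0,\dots,n$, of each fiber over $P$.  The flags $F^i$ make
$E\otimes\O$ a parabolic bundle, and subbundles and quotients are
given the induced filtrations.  For parabolic bundles, $\Hom(V,V')$
and $\Ext^1(V,V')$ denote $H^0$ and $H^1$ of the sheaf of maps which
preserve the filtrations, and $\langle V,V'\rangle$ is the Euler
characteristic of this sheaf.  The sheaf of all maps is written
$\sHom(V,V')$.  The usual long exact sequences hold, and they end with
$\Ext^1$.

By Serre duality, $\Phi(V,V')=\Ext^1(V,V')^*$ is the space of sections
of $\sHom(V',V)\otimes\omega(P)$ whose residues strictly lower the
filtrations.  We use this only when the filtrations of $V$ and $V'$
jump at different indices.  In that case it is enough that the
residues preserve them.

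A {\em general\/} point of a variety means one outside a suitable
countable union of proper closed subvarieties.  Generic smoothness,
applied to the strata of countably many Quot schemes, gives the
following principle.  {\em A chain of subbundles which exists at a
general point of a family extends along every tangent vector, with
constant splitting types and Schubert positions.}

A general parabolic bundle $V$ is a balanced bundle with general
filtrations, and a {\em general pair\/} consists of two of these,
chosen independently.  Every subbundle $R$ of a general $V$ satisfies
\begin{equation}\label{eqn:ext}
 \Ext^1(R,V/R)=0\,,
\end{equation}
because the obstruction map $\Ext^1(V,V)\to\Ext^1(R,V/R)$ is both
surjective and zero.  We call $R$ {\em isolated\/} if also
$\Hom(R,V/R)=0$.  In this case the variety of pairs (filtrations,
subbundle in the given Schubert positions) is \'etale at $R$ over the
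variety of filtrations.  Hence $R$ gives a general point of it.  In
particular $R$ is a general subbundle, and a general parabolic bundle.

\begin{lemma}[Schofield, Crawley-Boevey]\label{lemma:schofield}
Let $(V,V')$ be a general pair.

{\rm(a)} Some subbundle $R\subset V$ satisfies $-\langle
R,V'\rangle=\dim\Phi(V,V')$.  If $R$ has minimal rank, then $R$ is
isolated and $\Phi(R,V')=\Phi(V,V')$.

{\rm(b)} Some subbundle $M\subset V'$ satisfies $\langle
V,M\rangle=\dim\Hom(V,V')$.
\end{lemma}
\begin{proof}
Put $\delta(R)=-\langle R,V'\rangle$ and $h=\dim\Phi(V,V')$.  Since
$\Phi(R,V')\subset\Phi(V,V')$, we have $\delta(R)\leq h$ for
$R\subset V$.  The function $\delta$ is additive, and it does not
decrease when a parabolic subsheaf is saturated and given the induced
filtrations.

If $\Hom(V,V')=0$ then $\delta(V)=h$.  Otherwise let $K$ and $C$ be
the kernel and cokernel of a general map $V\to V'$, as sheaves on the
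weighted projective line.  Theorem~6.11 of \cite{CB} states that
$h=-\langle K,C\rangle$.  It follows that $\dim\Phi(\tilde K,V')\geq
h$ for a general deformation $\tilde K$ of $K$.  By induction on the
rank, $\tilde K$ has a subbundle with $\delta\geq h$, and we take the
saturation of its limit in $K$.

If $R$ has minimal rank, then $\delta>0$ on all its non-zero quotient
bundles.  The saturated image of a non-zero map $R\to V/R$ would then
give a subbundle of $V$ with $\delta>h$.  This proves (a), and (b) is
obtained by applying (a) to the dual bundles.
\end{proof}

\section{The Horn inequalities}

A subset $I=\{j_1<\dots<j_r\}$ of $\{1,\dots,l\}$ gives a Schubert
class $\sigma_I$ on $\Gr(r,\C^l)$, with partition
$(l-r+1-j_1,\dots,l-j_r)$.  A {\em Horn datum\/} is a tuple
$(r,e,I_1,\dots,I_m)$, where $1\leq r<l$ and each $I_i$ has $r$
elements, such that $q^e$ times the point class appears in the small
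quantum product
\begin{equation}\label{eqn:datum}
 (\sigma_{(1^r)})^d\cdot\sigma_{I_1}\cdots\sigma_{I_m}
\end{equation}
on $\Gr(r,\C^l)$.  We also allow the {\em trivial\/} datum, with $r=l$,
$e=d$, and all $I_i=\{1,\dots,l\}$.

Suppose $S$ is balanced of rank $l$ and degree $-d$, with general
complete flags at the points $p_i$.  Apply Belkale's shift operation
\cite[\S2.4]{Be} at $d$ additional points.  It identifies the above
coefficient with the number of subbundles $R\subset S$ of rank $r$ and
degree $-e$ in the Schubert positions $I_i$, this number being read as
zero when it is infinite.  Thus the Horn data are exactly the types of
the non-zero isolated subbundles of $S$.

\begin{thm}\label{thm:main}
Let $d\geq0$ and let $\lambda^1,\dots,\lambda^m$ be partitions in the
$l\times k$ rectangle.  The problem $(d;\lambda^1,\dots,\lambda^m)$ is
solvable if and only if both this problem and its dual satisfy the
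following inequalities for each of their Horn data
$(r,e,I_1,\dots,I_m)$.  First,
\begin{equation}\label{eqn:first}
 \sum_{i=1}^m\sum_{j\in I_i}\lambda^i_j
 \ \leq\ r(k+d)+ke+\max(m'-3,0)\,,
\end{equation}
where $m'$ is the number of indices $i$ for which the inner sum is
non-zero.  Second, if $c=\min(d,e)$ is smaller than $k$, then
\begin{equation}\label{eqn:second}
 \sum_{i=1}^m\sum_{j\in I_i}\max(\lambda^i_j-c,0)
 \ \leq\ (r+e)(k-c)+r(d-c)\,.
\end{equation}
In particular, these inequalities characterize the non-zero genus zero
Gromov-Witten invariants of $X$ with Schubert insertions of the
correct total codimension.
\end{thm}

For the trivial datum, (\ref{eqn:first}) is the usual parameter count
for the curve.  The inequality (\ref{eqn:second}) is then Buch's count
for the span in $\Gr(l+d,E)$, and its dual is the count for the
kernel.

Here are two examples with non-trivial data.  On $\Gr(8,\C^{16})$ one
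expects a $29$-dimensional family of curves of degree $16$ meeting six
Schubert varieties of shape $(7^7)$.  For $r=2$ and $I_i=\{6,7\}$, the
product (\ref{eqn:datum}) is $q^4$ times the point class.  Since
(\ref{eqn:first}) reads $84\leq83$, no such curve exists.

On $\Gr(4,\C^{14})$, the invariant
$\langle\sigma_{777},\sigma_{777},\sigma_{777},\sigma_{11},\sigma_5\rangle_2$
passes the counts for the curve, its span, and its kernel.  Take
$r=3$, $e=1$, $I_1=\dots=I_4=\{2,3,4\}$, and $I_5=\{1,3,4\}$.  Then
(\ref{eqn:first}) holds, but (\ref{eqn:second}) reads $40\leq39$, so
the invariant is zero.

\section{The obstruction space}

Let $\cZ$ be the smooth irreducible variety of tuples $(f,p_i,F^i)$
such that $f$ has degree $d$, the $p_i\in\C\subset\P^1$ are distinct,
and $f(p_i)$ lies in the open cell of $\Omega_{\lambda^i}(F^i)$.  The
problem is solvable exactly when the projection $\pi:\cZ\to\Fl^m$ is
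dominant.  At a general point of $\cZ$ the pair $(S,Q)$ is general.

The tangent space $\Lambda_i$ of the cell at $f(p_i)$ consists of the
maps $S_{p_i}\to Q_{p_i}$ which preserve the filtrations.  Exactly
$\lambda^i_j$ jumps of $Q_{p_i}$ come after the $j$th jump of
$S_{p_i}$.  A subbundle $R\subset S$ of type $(r,e,I_1,\dots,I_m)$
therefore has
\begin{equation}\label{eqn:euler}
 -\langle R,Q\rangle=\sum_i\sum_{j\in I_i}\lambda^i_j-r(k+d)-ke\,.
\end{equation}

We identify the cotangent space of $X$ at $x$ with the space $\fn_x$
of endomorphisms of $E$ which kill $x$ and have image in $x$.  Then
$\Lambda_i^\perp$ consists of the elements of $\fn_{f(p_i)}$ which
preserve $F^i$.  An element of $\Phi=\Phi(S,Q)$ is a form
\[
 \phi=A(t)\,dt\,,\qquad A(t)=\sum_i\frac{A_i}{t-p_i}\,,
\]
such that $A_i\in\Lambda_i^\perp$, $\sum A_i=0$, and
$A(t)\in\fn_{f(t)}$ for all $t$.  Let $\theta\in
H^0(\sHom(S,Q)\otimes\omega)$ be the derivative of $f$, and let
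$\Phi_0$ be the kernel of the map
\begin{equation}\label{eqn:trace}
 \Phi\to H^0(\omega^2(P))\,,\qquad \phi\mapsto\tr(\phi\theta)\,.
\end{equation}
The target has dimension $\max(m-3,0)$, and $\phi\in\Phi_0$ if and
only if $\tr(A_i\theta(p_i))=0$ for all $i$.  Cotangent vectors of
$\Fl$ at $F$ are identified with nilpotent endomorphisms preserving
$F$.

\begin{lemma}\label{lemma:tangent}
The annihilator of the image of $d\pi$ is the space of residues
$(A_1,\dots,A_m)$ of elements of $\Phi_0$.  The problem is solvable if
and only if $\Phi_0=0$ at a general point of $\cZ$.
\end{lemma}
\begin{proof}
A tangent vector of $\cZ$ is given by $\sigma\in H^0(\sHom(S,Q))$,
velocities $\xi_i$ of the points, and elements $Y_i\in\End(E)$ moving
the flags.  The condition is that $\sigma(p_i)+\xi_i\theta(p_i)$
agrees modulo $\Lambda_i$ with the map induced by $Y_i$.  A covector
$(A_i)$ kills all of these exactly when $A_i\in\Lambda_i^\perp$,
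$\tr(A_i\theta(p_i))=0$, and $\sum\tr(A_i\sigma(p_i))=0$ for every
$\sigma$.  By Serre duality, the last condition says that the $A_i$
are the residues of a section of $\sHom(Q,S)\otimes\omega(P)$.  The
second claim follows from generic smoothness.
\end{proof}

\begin{lemma}\label{lemma:span}
At a general point of $\cZ$, let $R\subset S$ be an isolated subbundle
of type $(r,e,I_1,\dots,I_m)$, and put $c=\min(d,e)$.  Let $W$ be the
span of $R$ if $e\leq d$, and the span of $S$ if $e>d$.  Let $Q_R$ be
the cokernel of $W\otimes\O\to Q$.  If $c\geq k$ then $Q_R$ has rank
zero.  If $c<k$ then $(R,Q_R)$ is a general pair of bundles,
$\Phi(R,Q_R)\subset\Phi_0$, and {\rm(\ref{eqn:second})} is the
inequality $\langle R,Q_R\rangle\geq0$.
\end{lemma}
\begin{proof}
As $R$ is isolated, the chain $R\subset S\subset E\otimes\O$ is
general, and the flags on $Q$ are independent of this chain and of the
flags on $R$.  If $e>d$ then $Q_R$ is trivial of rank $\max(k-d,0)$.

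Suppose $e\leq d$.  The balanced bundle $S/R$ has no positive summand,
so $H^1(\sHom(S/R,Q))=0$.  Hence $S$ follows every deformation of $R$
in $E\otimes\O$.  Thus $R$ is general there, and $\dim W=\min(n,r+e)$.
Every map $S/R\to(E/W)\otimes\O$ lifts to $(E\otimes\O)/R$, because
$(W\otimes\O)/R$ is globally generated.  The map
$S/R\to(E/W)\otimes\O$ is therefore general, and its cokernel is
$Q_R$.  It is generically surjective if $e\geq k$.  If $e<k$, it is
the inclusion of a subbundle with balanced quotient.

When $c<k$ we conclude that $Q_R$ is balanced of rank $k-c$ and degree
$d-c$, with general filtrations which jump at the first $k-c$ jumps of
$Q$.  This gives the value of $\langle R,Q_R\rangle$.  Finally,
$\theta$ maps $R$ to zero in $Q_R$ since $W$ is constant, so
$\Phi(R,Q_R)\subset\Phi_0$.
\end{proof}

We can now see that the inequalities are necessary.  If the problem is
solvable then $\Phi_0=0$, and (\ref{eqn:second}) follows from
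Lemma~\ref{lemma:span}.  Furthermore, (\ref{eqn:trace}) embeds
$\Phi(R,Q)$ in the space of quadratic differentials with at most
simple poles at $m'$ given points.  Together with (\ref{eqn:euler})
this proves (\ref{eqn:first}).

For the converse it will suffice to consider minimal obstructions.
Call the problem a {\em circuit\/} if, at a general point of $\cZ$,
the space $\Phi_0$ is spanned by a single form $\phi\neq0$, and all
the residues $A_i$ of this form are non-zero.  We fix a circuit for
the next two sections.

\section{The obstruction on a broken curve}

By Lemma~\ref{lemma:tangent}, the closure $D$ of $\pi(\cZ)$ is an
irreducible hypersurface in $\Fl^m$.  Let $L\subset T^*\Fl^m$ be its
conormal variety.  We regard the $A_i$ as matrix valued functions on
$L$, and write $A_J=\sum_{i\in J}A_i$.

\begin{lemma}\label{lemma:poisson}
Let $I,J,K$ be disjoint sets of indices.  If $A_IA_J$ and $A_JA_K$
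vanish on $L$ and $A_J$ does not, then $A_IA_K$ vanishes on $L$.
\end{lemma}
\begin{proof}
The $A_i$ are the moment maps for the actions of $\GL(E)$ on the
separate factors.  For $u,v\in\End(E)$, the Poisson bracket of
$\tr(uA_IA_J)$ and $\tr(vA_JA_K)$ is therefore
$\pm\tr(A_J[uA_I,A_Kv])$.  On $L$ this equals $\pm\tr(uA_IA_KvA_J)$,
and it vanishes because $L$ is Lagrangian.  Since $u$ and $v$ are
arbitrary, the lemma follows.
\end{proof}

Write $i\sim j$ if $A_iA_j=A_jA_i=0$ on $L$.  Since $A_i^2=0$ and
$A_i\neq0$, Lemma~\ref{lemma:poisson} shows that this is an
equivalence relation.

Let $\{1,\dots,m\}=J_1\sqcup J_2$ with both parts non-empty, and let
$d=d_1+d_2$.  Let $\cY$ be the smooth irreducible variety of tuples
$(f_1,f_2,p_i,F^i)$ such that $f_a$ has degree $d_a$ and
$f_1(\infty)=f_2(\infty)$, the points $p_i\in\C$ with $i\in J_a$ are
distinct, and $f_a(p_i)$ lies in the open cell of
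$\Omega_{\lambda^i}(F^i)$ for $i\in J_a$.  These broken curves can be
smoothed, so $\cY$ maps to $D$.

\begin{lemma}\label{lemma:broken}
If $\cY$ dominates $D$, then $J_1$ or $J_2$ is contained in a single
equivalence class.
\end{lemma}
\begin{proof}
As in Lemma~\ref{lemma:tangent}, a covector $(A_i)$ kills the image of
the tangent space of $\cY$ exactly when $A_i\in\Lambda_i^\perp$,
$\tr(A_i\theta(p_i))=0$, $\sum A_i=0$, and
\begin{equation}\label{eqn:half}
 \sum_{i\in J_a}\frac{A_i}{t-p_i}\in\fn_{f_a(t)}
 \qquad\text{for } a=1,2 \text{ and all } t\,.
\end{equation}
Over a dense open subset of $\cY$, these linear equations have
constant rank and define a line bundle $\cW'$ which dominates $L$.  We
work at a general point of $\cW'$.  Put $x=f_1(\infty)$ and
$B=A_{J_1}=-A_{J_2}\in\fn_x$.  Then $B\neq0$, since otherwise we would
get a second solution by replacing the $A_i$ for $i\in J_2$ with zero.

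\smallskip\noindent{\em Smoothing the node.}
Choose a complement $x'$ of $x$ which is transversal to all the spaces
$f_a(p_i)$.  We use $E=x\oplus x'$ to regard maps between $x$ and $x'$
as endomorphisms of $E$.  The space $f_a(t)$ is the graph of a
rational function $Z_a(t)=\theta_a/t+O(t^{-2})$ with values in
$\Hom(x,x')$.  Expanding (\ref{eqn:half}) at infinity gives
\[
 M_a:=\sum_{i\in J_a}p_iA_i=[\theta_a,A_{J_a}]+\nu_a
 \qquad\text{with } \nu_a\in\fn_x\,.
\]

For small $\eps\neq0$ the two terms of $Z_1(t)+Z_2(1/(\eps t))$ have
disjoint poles, so this function defines a map of degree $d_1+d_2$.
Mark the points $p_i$ for $i\in J_1$ and $1/(\eps p_i)$ for $i\in
J_2$.  The value at the $i$th point has been translated by $\eps
p_i\theta_2+O(\eps^2)$ if $i\in J_1$, and by $\eps
p_i\theta_1+O(\eps^2)$ if $i\in J_2$.  Applying the same translations
to the flags gives an arc in $D$.  Since $(A_i)$ is conormal to $D$,
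we obtain $\tr(M_1\theta_2)+\tr(M_2\theta_1)=0$, that is,
\begin{equation}\label{eqn:smooth}
 \tr(\nu_1\theta_2)+\tr(\nu_2\theta_1)=0\,.
\end{equation}

\smallskip\noindent{\em Turning one component.}
Let $G$ be the group of automorphisms of $E$ which preserve $x$ and
commute with $B$.  Applying $g\in G$ to $f_2$ and to the $F^i$ and
$A_i$ with $i\in J_2$ preserves the equations of $\cW'$.  As $G$ is
connected, (\ref{eqn:smooth}) and its consequences remain true after
this substitution.  For $g=1+u$ with $u\in\fn_x$, the only change is
that $u\theta_2B+B\theta_2u$ is subtracted from $\nu_2$.  Hence
\begin{equation}\label{eqn:anti}
 \theta_1B\theta_2+\theta_2B\theta_1=0\,.
\end{equation}
The elements of $G$ which preserve $x'$ conjugate $\theta_2$ and
$\nu_2$, and they induce all automorphisms of $\im B$.  We claim that
\begin{equation}\label{eqn:cases}
 (\theta_1B=0 \text{ or } B\theta_2=0)
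 \quad\text{and}\quad
 (\theta_2B=0 \text{ or } B\theta_1=0)\,.
\end{equation}

Put $x''=x'\cap\ker B$.  If $x''\neq0$, then taking $g=1+u$ with
$u\in\Hom(x',x'')$ shows that both terms of (\ref{eqn:anti}) vanish.
The same holds by duality if $\im B\neq x$.  In these cases
(\ref{eqn:cases}) follows by letting $g$ act on $\im B$.  Otherwise
$B:x'\to x$ is an isomorphism, and $B\theta_1\in\End(x)$ anticommutes
with all conjugates of $B\theta_2$.  If $B\theta_2\neq0$, the span of
these conjugates contains the identity or all traceless matrices, and
this forces $B\theta_1=0$.  So (\ref{eqn:cases}) holds here too.

Suppose that $\theta_aB=B\theta_a=0$ for some $a$, say $a=1$.  The
rank of $\theta_1$ is $\min(d_1,l,k)$, by Buch's bound on the span and
the example $Z_1=\sum_{j=1}^{d_1}u_j/(t-z_j)$ with general maps $u_j$
of rank one.  As $\theta_1$ is neither injective nor surjective, its
rank is $d_1$.  Buch's bounds now show that $\ker\theta_1\subset x$ is
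the kernel of $f_1$, and that $x+\im\theta_1$ is its span.  Therefore
$BA_i=A_iB=0$ for all $i\in J_1$.  Lemma~\ref{lemma:poisson} with
$J=J_2$ shows that the elements of $J_1$ are equivalent.

By (\ref{eqn:cases}) and duality, it remains to treat the case where
$\theta_aB\neq0$ and $B\theta_a=0$ for both values of $a$.  Both maps
$\theta_a$ then have image in $x''$, so (\ref{eqn:smooth}) gives
\[
 \tr(\nu_1\gamma\theta_2)+\tr(\nu_2\gamma^{-1}\theta_1)=0
 \qquad\text{for all } \gamma\in\GL(x'')\,.
\]
Scaling $\gamma$ shows that each term is zero, so
$\theta_2\nu_1(x'')=0$.  This stays true when $\theta_2$ is conjugated
by elements of $G$ preserving $x'$.  The orbit of any non-zero vector
of $x$ spans a space containing $\im B$, and $\theta_2B\neq0$.  We
conclude that $\nu_1(x'')=0$.  Since $M_1=\theta_1B+\nu_1$, we have
proved that
\begin{equation}\label{eqn:stationary}
 M_1(\ker B)=0\,.
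\end{equation}

\smallskip\noindent{\em Sliding the node.}
Consider the local flow on tuples $(f_1,p_i,F^i,A_i)_{i\in J_1}$ which
fixes the flags and is given by
\[
 f_1^\eps(t)=f_1\Big(\frac{t}{1+\eps t}\Big)\,,\qquad
 p_i^\eps=\frac{p_i}{1-\eps p_i}\,,\qquad
 A_i^\eps=\frac{A_i}{1-\eps p_i}\,.
\]
It preserves (\ref{eqn:half}) and the conditions at the marked points,
and it satisfies $dB^\eps/d\eps=M_1^\eps$.  Because $\nu_1(x'')=0$, we
can write $\nu_1=uB$ with $u\in\End(x)$.  To first order, the flow
moves the pair $(x,B)$ by the automorphism $1+\eps(\theta_1+u)$.
Applying this automorphism to the data on the second component, we get
a first order solution of the equations of $\cW'$, that is, a tangent
vector of $\cW'$.

The vector field of the flow is thus tangent to the image of $\cW'$ at
its general points.  The flow therefore stays in this image, and
(\ref{eqn:stationary}) holds for all small $\eps$.  It follows that
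$\ker B^\eps$ is constant.  The functions $1/(1-\eps p_i)$ of $\eps$
are linearly independent, so each $A_i$ with $i\in J_1$ kills $\ker
B$.  Also $\ker B$ contains $f_1^\eps(\infty)=f_1(1/\eps)$ for small
$\eps$, so it contains the span of $f_1$.  Hence $A_iA_j=0$ for all
$i,j\in J_1$.
\end{proof}

\begin{thm}\label{thm:products}
If a circuit has $\dim\Phi\leq m-3$, then $A_iA_j=0$ for all $i$ and
$j$.
\end{thm}
\begin{proof}
The conditions $\sum\xi_i\tr(A'_i\theta(p_i))=0$ for $(A'_i)\in\Phi$
leave a space of velocities $\xi$ of dimension at least four.  By
duality, each of these comes from a tangent vector in the kernel of
$d\pi$.  So the cross-ratio of some four marked points is not locally
constant on a general fiber of $\pi$.

Let $\overline\cZ\subset\Mb_{0,m}(X,d)\times\Fl^m$ be defined by the
conditions $f(p_i)\in\Omega_{\lambda^i}(F^i)$.  This is a bundle over
the irreducible space of stable maps, with a product of Schubert
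varieties as fiber.  It is projective and its image is $D$.

If the cross-ratio of four points moves, then a general fiber of
$\overline\cZ\to D$ maps onto $\Mb_{0,4}$.  The preimage of a boundary
point of $\Mb_{0,4}$ is a union of boundary divisors \cite{FP}.  For
each splitting of the four indices into two pairs, we therefore find a
variety $\cY$ which dominates $D$, such that $J_1$ and $J_2$ contain
one pair each.  By Lemma~\ref{lemma:broken}, one pair in each
splitting is equivalent.  Hence three of the four indices are
equivalent.

If there were three or more equivalence classes, then every point
would have constant cross-ratio with representatives of three fixed
classes.  All cross-ratios would then be constant.  If there were
exactly two classes, each would have at least two elements, as $\sum
A_i=0$.  The cross-ratios with two indices from each class would be
constant, and these again determine all the others.  So there is only
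one class.
\end{proof}

\section{The span of an obstruction}

In this section we assume that $A_iA_j=0$ for all $i,j$.  Over a dense
open subset of $\cZ$, the spaces $\Phi$ and $\Phi_0$ are defined by
linear equations of constant rank.  They form vector bundles
$\cV\supset\cW$, and we work at a general point of $\cW$.

Put $T=Q^\vee\subset E^\vee\otimes\O$.  Let $S'\subset S$ and
$T'\subset T$ be the smallest subbundles such that $\phi$ is a section
of $S'\otimes T'\otimes\omega(P)$.  They have the same rank $\rho$,
and their spans are orthogonal because $A(t)A(t')=0$.

For a bundle $V$ we write $V^\natural=H^0(V^\vee(-1))$.  Define
$S_1\supset S'$ by letting $S_1/S'$ be the sum of the summands of
non-negative degree in $S/S'$, and define $T_1\supset T'$ in the same
way.  The pairing between $S_t$ and $T_{t'}$ vanishes for $t=t'$, so
it is $t-t'$ times an element of $S^\natural\otimes T^\natural$.  The
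restrictions $S_1^\natural\to S'^\natural$ and $T_1^\natural\to
T'^\natural$ are injective.  We deduce that
\begin{equation}\label{eqn:hull}
\begin{gathered}
 \text{$S/S_1$ and $T/T_1$ are negative, and}\\
 \text{the spans of $S_1$ and $T_1$ are orthogonal.}
\end{gathered}
\end{equation}
If $T_1$ is a trivial bundle, it is orthogonal to the span of $S$.
Then (\ref{eqn:hull}) remains true with $S$ in place of $S_1$.  We
allow this second choice of $S_1$ in the next two lemmas.

\begin{lemma}\label{lemma:deform}
{\rm(a)} Take a first order deformation of $S'\subset S_1$, $T'\subset
T_1$, and $\phi$, trivialized near $P$.  Take also deformations of the
maps $S_1\to E\otimes\O$ and $T_1\to E^\vee\otimes\O$ which are
orthogonal over each point of $\P^1$.  These are induced by a tangent
vector of $\cV$ along which the points $p_i$ and the filtrations of
$S_1$ and $T_1$ are constant.

{\rm(b)} The pair of parabolic bundles $S'\subset S_1$, together with
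the subspaces $\im A_i\subset S'_{p_i}$, is general among such data
with the same ranks, degrees, and Schubert positions.  In particular
$(S',S_1/S')$ is a general pair.
\end{lemma}
\begin{proof}
(a) The obstruction to extending $S$ as a subbundle between $S_1$ and
$T_1^\perp$ lies in $H^1((S/S_1)^\vee\otimes(T/T_1)^\vee)=0$.  Choose
an extension.  For each $i$ there is a first order automorphism $g_i$
of $E$ which carries the fibers of $S_1$, $S$, and $T_1$ at $p_i$ to
their deformations, compatibly with the trivializations.  Replace
$F^i$ by $g_iF^i$.  The new residue is $g_iA_ig_i^{-1}$, so we have a
tangent vector of $\cV$.

(b) It suffices to show that each first order deformation of these
data is induced by a tangent vector of $\cW$.  Such a deformation is
obtained by regluing $S_1$ around a general point of $\P^1$, with a
transition function which preserves $S'$.  Near this point $\phi$ is a
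non-degenerate tensor in $S'\otimes T'$.  We can therefore reglue
$T'\subset T_1$ so that $\phi$ extends.

Let $W$ and $W'$ be the spans of $S_1$ and $T_1$.  The maps $S_1\to
W\otimes\O$ and $T_1\to W'\otimes\O$ extend to the deformed bundles,
since $H^1(S_1^\vee)=H^1(T_1^\vee)=0$.  Now apply (a).  As $W$ and
$W'$ are constant and orthogonal, the equation $\tr(\phi\theta)=0$
persists.  The resulting vector is thus tangent to $\cW$.
\end{proof}

The argument now depends on whether $S'$ can move out of $S_1$ while
keeping its Schubert positions.

\begin{lemma}\label{lemma:stay}
If $\Hom(S',S/S')=\Hom(S',S_1/S')$, then {\rm(\ref{eqn:second})} fails
for some Horn datum.
\end{lemma}
\begin{proof}
By Lemmas \ref{lemma:deform}(b) and \ref{lemma:schofield}(b), there is
a subbundle $R$ between $S'$ and $S_1$ with $\langle
S',R/S'\rangle=\dim\Hom(S',S/S')$.  Using (\ref{eqn:ext}) we get
$\langle S',S/R\rangle=0$ and $\Ext^1(S',S/R)=0$, so
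\begin{equation}\label{eqn:trap}
 \Hom(S',S/R)=0\,.
\end{equation}
Now let $R$ have minimal rank among all subbundles between $S'$ and
$S_1$ which satisfy (\ref{eqn:trap}).  The kernel of any element of
$\Hom(R,S/R)$ contains $S'$ and again satisfies (\ref{eqn:trap}).
Hence $R$ is isolated.  Let $(r,e,I_1,\dots,I_m)$ be its type.

If $e>d$, the balanced bundle $S/R$ has no negative quotient, so
$S_1=S$.  In every case, then, the space $W$ of Lemma~\ref{lemma:span}
lies in the span of $S_1$ and is killed by $\phi$.  It follows that
$c<k$ and $\phi\in\Phi(R,Q_R)$.  Lemma~\ref{lemma:schofield}(a) gives
a subbundle $R'$, isolated in $R$, with $\langle R',Q_R\rangle<0$ and
$\Phi(R',Q_R)=\Phi(R,Q_R)$.  In particular $S'\subset R'$.  It remains
to prove that $R'=R$.

Let $j\in\Hom(S',S/S')=\Hom(S',S_1/S')$.  By the proof of
Lemma~\ref{lemma:deform}(b), there is a tangent vector of $\cW$ along
which the parabolic bundle $S_1$ is constant and $S'$ moves by $j$.
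The chain $S'\subset R'\subset R\subset S_1$ extends along this
vector.  Neither $R$ nor $R'$ can move, because
$\Hom(R,S_1/R)=\Hom(R',R/R')=0$.  Thus $j$ takes values in $R'/S'$.

We have shown that the map $\Hom(S',S/S')\to\Hom(S',S/R')$ is zero.
On the other hand $R'$ is a general parabolic bundle, so
$\Ext^1(S',R'/S')=0$ and this map is surjective.  Hence $R'$ satisfies
(\ref{eqn:trap}), and $R'=R$ by minimality.
\end{proof}

From here on $S_1$ and $T_1$ have their original meaning.

\begin{lemma}\label{lemma:move}
Suppose that neither $S_1$ nor $T_1$ is a trivial bundle, and that
\[
 \Hom(S',S/S')\neq\Hom(S',S_1/S')\,,\qquad
 \Hom(T',T/T')\neq\Hom(T',T_1/T')\,.
\]
Then $\dim\Phi\geq m-2$.
\end{lemma}
\begin{proof}
Let $-s$, $-s'$, $-y$, $-y'$ be the degrees of $S'$, $T'$, $S_1$,
$T_1$.  Then $s\geq y\geq1$ and $s'\geq y'\geq1$, and both $S/S_1$ and
$T/T_1$ are non-zero.  Let $\Phi_1\subset\Phi$ consist of the forms
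which map to zero in $(S/S')\otimes(T/T')\otimes\omega(P)$.  We will
bound the dimensions of $\Phi_1$ and $\Phi/\Phi_1$ separately.

\smallskip\noindent{\em Step 1: Deforming the pairing.}
Let $\cK\subset S_1^\natural\otimes T_1^\natural$ be the space of
tensors $\kappa$ such that $(t-t')\kappa$ lies in the image of
\[
 \big(H^0(S_1^\vee)\otimes E\big)\oplus\big(E^\vee\otimes H^0(T_1^\vee)\big)
 \to H^0(S_1^\vee)\otimes H^0(T_1^\vee)\,.
\]
The source is the space of deformations of the two inclusions.  By
Lemma~\ref{lemma:deform}(a), each $\kappa\in\cK$ gives a tangent
vector $v_\kappa$ of $\cV$, which we choose linearly in $\kappa$.
Along $v_\kappa$ the abstract pairs $S'\subset S_1$ and $T'\subset
T_1$ are constant, and the pairing of $S_1$ with $T_1$ becomes
$\eps(t-t')\kappa$.  If $\kappa\neq0$ then $A(t)A(t')$ becomes
non-zero, so $v_\kappa$ is not tangent to $\cW$.

We claim that $\cK^\perp$ contains no tensor of rank one.  Let
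$U\subset H^0(S_1^\vee)^*$ and $U'\subset H^0(T_1^\vee)^*$ be the
annihilators of $E^\vee$ and $E$.  In homogeneous coordinates, an
element of $\cK^\perp$ has the form $(t_0\otimes t_1-t_1\otimes t_0)w$
with $w\in U\otimes U'$.  Here linear forms act by the transpose of
multiplication.  Every non-zero linear form acts injectively on $U$,
because $E^\vee$ generates $S_1^\vee$, and the same holds for $U'$.

Let $w$ be a non-degenerate tensor in $U_0\otimes U_0'$, where $\dim
U_0=\dim U_0'=h\geq1$.  A pencil of square matrices has a singular
member, so $\dim(t_0U_0+t_1U_0)\geq h+1$, and likewise for $U_0'$.
Our element is thus obtained from a tensor of rank $2h$ in
$U_0^{\oplus2}\otimes U_0'^{\oplus2}$ by applying to each factor a map
whose kernel has dimension at most $h-1$.  Its rank is at least two,
as claimed.  Since $\P(\cK^\perp)$ misses the Segre variety, we also
get $\dim\cK\geq y+y'-1$.

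\smallskip\noindent{\em Step 2: The dimension of $\Phi_1$.}
Let $\cT$ be the space of tangent vectors of $\cV$ along which $S'$
and $T'$ extend, with $\phi$ remaining a section of $S'\otimes
T'\otimes\omega(P)$.  It contains the tangent space $\cT_0$ of $\cW$.
This space maps onto the tangent space of $\cZ$ with kernel $\C\phi$.
Since $\cT\cap\Phi\subset\Phi_1$, we have
$\dim\Phi_1\geq1+\dim\cT/\cT_0$.

The deformation classes of $S/S'$ and $T/T'$ define a linear map
\[
 \cT\to H^1(\sHom(S_1/S',S/S_1))\oplus H^1(\sHom(T_1/T',T/T_1))\,.
\]
Its target has dimension at least $(s-y)+(s'-y')$.  The map vanishes
on $\cT_0$, where splitting types are constant, and on the vectors
$v_\kappa$.

This map is also surjective.  Indeed, we may fix $f$, deform the
inclusion $S'\to S$ arbitrarily, and move the flags along with it.
The resulting map $H^0(\sHom(S',S))\to H^1(\sEnd(S/S'))$ is onto
because $H^1(\sEnd S)=0$, and the same applies to $T$.  We conclude
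that
\begin{equation}\label{eqn:phione}
 \dim\Phi_1\ \geq\ 1+(s-y)+(s'-y')+(y+y'-1)\ =\ s+s'\,.
\end{equation}

If $\rho=1$, then every section of the line bundle $S'\otimes
T'\otimes\omega(P)$ lies in $\Phi_0$, as its residues are multiples of
the $A_i$.  This line bundle must then have degree zero.  So
$s+s'=m-2$ and we are done.  Assume from now on that $\rho\geq2$.

\smallskip\noindent{\em Step 3: A section without base points.}
For $\kappa\in\cK$, compare $v_\kappa$ with a tangent vector of $\cW$
which has the same image in the tangent space of $\cZ$.  The two
deformations of $S'\subset S_1$ differ by compatible parabolic maps
$j:S'\to S/S'$ and $j_1:S_1\to S/S_1$.  Let $V\subset S_1^\natural$ be
spanned by all the compositions $aj_1$ which arise in this way, with
$a\in(S/S_1)^\natural=(S/S')^\natural$.  Define $V'\subset
T_1^\natural$ similarly.

The pairing of $S_1$ with $T_1$ stays zero along $\cW$, so
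\[
 \cK\ \subset\ V\otimes T_1^\natural+S_1^\natural\otimes V'\,.
\]
By Step 1, the subspaces $V$ and $V'$ cannot both be proper.  The
lemma is self-dual, so we may assume $V=S_1^\natural$.

We claim that the sections in $S_1^\natural$ do not all vanish on any
fiber of $S'$, nor on any of the spaces $\im A_i$.  This is clear if
$S$ is negative.  Otherwise $S$ is a sum of copies of $\O$ and
$\O(-1)$, and so is $S_1$ by (\ref{eqn:hull}).  The sections then
define the projection $S_1\to\O(-1)^y$.  By
Lemma~\ref{lemma:deform}(b), the bundle $S'$ is balanced, the map
$S'\to\O(-1)^y$ is general, and the $\im A_i$ are general subspaces.
Either $S'$ has a summand $\O(-1)$, or it has at least two summands,
all of degree at most $-2$.  In both cases a general map
$S'\to\O(-1)^y$ is nowhere zero, which proves the claim.

Put $N=(T/T')^\vee\subset Q$ and $Q'=Q/N$, so that $\phi:Q'\to
S'\otimes\omega(P)$ is generically invertible.  Choose general
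elements
\[
 b\in H^0(N(-1))\,,\quad j'\in\Hom(N,Q')\,,\quad
 a\in(S/S')^\natural\,,\quad j\in\Hom(S',S/S')\,,
\]
and set $\alpha=aj$ and $\beta=j'b$.  The hypothesis on $T'$ gives
$\beta\neq0$.  By the claim, $\alpha A_i\neq0$ for all $i$, and
$\alpha$ has no zero in common with $\beta$.  Moreover, $a$ and $b$
move in non-zero systems without base points.  They therefore vanish
only at points outside $P$ where $\phi$ is invertible.

\smallskip\noindent{\em Step 4: The dimension of $\Phi/\Phi_1$.}
Identify the tangent bundle of $\P^1$ with $\O(2)$.  Let $\Xi$ be the
space of tuples $\xi=(\xi_i)$ of tangent vectors at the points $p_i$
for which there exist
\[
 \psi\in H^0(\sHom(Q',\O(1))\otimes\omega(P))\,,\qquad
 \psi'\in H^0(\sHom(\O(-1),S')\otimes\omega(P))
\]
with residues $\xi_i\alpha A_i$ and $\xi_iA_i\beta$.  By Serre
duality, this means that $\sum\xi_i\,\alpha'A_i\beta'=0$ for all
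$\alpha'\in S'^\natural$ and $\beta'\in T'^\natural$ such that
$\alpha'=\alpha$ or $\beta'=\beta$.  Hence $\dim\Xi\geq m-(s+s'-1)$.

Each $\xi\in\Xi$ defines a linear form $(A_i')\mapsto\sum\xi_i\,aA_i'b$
on $\Phi$, which vanishes on $\Phi_1$.  We will show that if this form
is zero, then $\xi$ is the restriction of a global vector field.  This
gives $\dim\Phi/\Phi_1\geq m-s-s'-2$, which together with
(\ref{eqn:phione}) proves the lemma.

So suppose the form is zero.  By duality there is a section $\sigma\in
H^0(\sHom(S,Q))$ such that $\sigma_i:=\sigma(p_i)+\xi_i\,ba$ lies in
$\Lambda_i$ for all $i$.  We first show that $\sigma$ factors as a map
$S/S'\to N$.

Fix $i$, move the flag on $S_{p_i}$ by $g\in\End(S_{p_i})$, and lift
this motion to $\cW$.  The derivative $\dot\phi$ maps $N$ into
$S'\otimes\omega(P)$.  Its residue $\dot A_h$ lies in
$\Lambda_h^\perp$ for $h\neq i$, and $\dot A_i\in
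gA_i+\Lambda_i^\perp$.  The residue theorem gives
\[
 0=\sum_h\tr(\dot A_h\sigma_h)=\tr(gA_i\sigma(p_i))\,.
\]
As $g$ and $i$ are arbitrary, $\phi\sigma$ has no poles.  It is
therefore zero, because $H^0(\sEnd S\otimes\omega)=0$.  In the same
way $\sigma\phi=0$, so $\sigma$ factors as stated.

The forms $\sigma j\phi+b\psi$ and $\phi j'\sigma+\psi'a$ have
residues $\sigma_ijA_i$ and $A_ij'\sigma_i$, which preserve the
filtrations.  These forms thus belong to $\Phi(N,Q')$ and
$\Phi(S',S/S')$.  Both spaces are zero by (\ref{eqn:ext}), so
\begin{equation}\label{eqn:two}
 \sigma j\phi=-b\psi\,,\qquad \phi j'\sigma=-\psi'a\,.
\end{equation}
Computing $\phi j'\sigma j\phi$ in two ways, we find
$(\phi\beta)\psi=\psi'(\alpha\phi)$.  There is therefore a rational
vector field $\eta$ such that $\psi=\eta\,\alpha\phi$ and
$\psi'=\eta\,\phi\beta$.

Suppose $\eta$ has a pole at $t$.  By (\ref{eqn:two}),
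$\eta\,b\alpha=-\sigma j$ is regular, so $\alpha(t)=0$ if $b(t)\neq0$.
If $b(t)=0$, then $\psi$ is regular and $\phi$ is invertible at $t$,
and again $\alpha(t)=0$.  Symmetrically $\beta(t)=0$, which
contradicts Step~3.  Hence $\eta$ is regular.  The residues of $\psi$
now give $\xi_i\alpha A_i=\eta(p_i)\alpha A_i$, so $\xi_i=\eta(p_i)$
for all $i$.
\end{proof}

\section{The non-zero invariants and classes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity was shown after Lemma~\ref{lemma:span}.  Suppose that the
problem is not solvable, so that $\Phi_0\neq0$ at a general point.

The space $\Phi_0$ depends only on $f$, the points $p_i$, the
partitions, and the flags induced on $S_{p_i}$ and $Q_{p_i}$.
Removing a corner from $\lambda^i$ replaces $\Lambda_i^\perp$ by a
hyperplane, so it lowers $\dim\Phi_0$ by at most one.  Remove boxes
until the partitions are minimal subject to $\Phi_0\neq0$, and discard
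the empty ones.  The result is a circuit.

A Horn datum for this circuit extends to the original problem, by
taking $\sigma_{I_i}=1$ at the discarded points.  A failure of
(\ref{eqn:first}) or (\ref{eqn:second}) persists when boxes are added.
We may therefore assume that the problem is a circuit.

If $\dim\Phi>\max(m-3,0)$, then Lemma~\ref{lemma:schofield}(a) gives
an isolated subbundle $R\subset S$ with $-\langle
R,Q\rangle>\max(m-3,0)$.  By (\ref{eqn:euler}), its type violates
(\ref{eqn:first}).

Otherwise $1\leq\dim\Phi\leq m-3$, and all products $A_iA_j$ vanish by
Theorem~\ref{thm:products}.  One of the hypotheses of
Lemma~\ref{lemma:move} must then fail.  After passing to the dual
problem if necessary, either $T_1$ is trivial or
$\Hom(S',S/S')=\Hom(S',S_1/S')$.  In the first case we replace $S_1$
by $S$, which makes this equality hold as well.  By
Lemma~\ref{lemma:stay}, some Horn datum violates (\ref{eqn:second}).
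\end{proof}

Finally, suppose that $m\geq3$ and $\sum|\lambda^i|=lk+dn+h$ with
$0\leq h\leq m-3$.  The Gromov-Witten class of Kontsevich and Manin
\cite{KM} is the push-forward to $H^{2h}(\Mb_{0,m})$ of the product of
the classes $\operatorname{ev}_i^*\sigma_{\lambda^i}$ on
$\Mb_{0,m}(X,d)$.

\begin{cor}
This class is non-zero if and only if the inequalities of
Theorem~\ref{thm:main} hold and, for every Horn datum,
\[
 \sum_{i=1}^m\sum_{j\in I_i}\lambda^i_j\ \leq\ r(k+d)+ke+h\,.
\]
\end{cor}
\begin{proof}
By Kleiman's transversality theorem, the class is the push-forward of
a general fiber of $\overline\cZ\to\Fl^m$.  It is non-zero exactly
when this fiber is non-empty and generically finite over its image in
$\Mb_{0,m}$.  The relative tangent space at a general point is
$\Hom(S,Q)$, which has dimension $\dim\Phi-h$.  By
Lemma~\ref{lemma:schofield}(a) and (\ref{eqn:euler}), the displayed
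inequalities say that $\dim\Phi\leq h$.
\end{proof}

When $h=0$ the displayed inequalities force $\Phi=0$, so they imply
all the others.  This case is Belkale's quantum Horn theorem
\cite{Be}.  The case $h=m-3$ describes the non-zero structure
constants of the big quantum ring.

\end{document}
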